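\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title{Mott Transition in the\\ Infinite Dimensional Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the paramagnetic half-filled Hubbard model on the Bethe lattice
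of infinite coordination, that is the equation of dynamical mean field theory,
with no approximation on the impurity problem. We prove that it has a
metal-insulator transition at zero temperature. For weak repulsion $U$ every
solution is a Fermi liquid: the quasi-particle weight is positive, the local
spin susceptibility is finite and the density of states at the Fermi level
keeps its free value. For strong repulsion every solution has a gap $U-O(1)$
and an unscreened local moment. The proofs use Ward Identities and
Schwinger-Dyson equations to obtain closed inequalities for the solutions.
\end{abstract}

\tableofcontents

\section{Main Results}

\subsection{Introduction}

Band theory predicts that a half-filled band conducts. Mott \cite{Mott} argued
that a strong repulsion makes it insulating, even without magnetic order, and
the Hubbard model is the standard setting for this question. In one dimension
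its Bethe ansatz solution \cite{LW} is insulating for every $U>0$, and on cubic
lattices of higher dimension antiferromagnetism is expected to hide the effect.
The approximations of Hubbard \cite{Hub} and of Brinkman and Rice \cite{BrR}
both give a transition, but the first has no Fermi liquid and the second has no
Hubbard bands.

The accepted picture comes from the limit of {\it infinite coordination}
\cite{MV}. There the model is reduced to one Anderson impurity in a bath which
has to be found self-consistently \cite{GK,Jar}; this is {\it dynamical mean
field theory} (DMFT), see \cite{GKKR}. Its paramagnetic solution on the Bethe
lattice is believed to be a Fermi liquid for small $U$ and a gapped insulator
for large $U$. In units of the hopping, numerical work finds an insulator for
$U$ above about $5$ and a metal for $U$ below about $6$ \cite{MSKRF,Bul}. The
way in which the metal disappears has been disputed \cite{Keh,NG}.

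We know of no proof that the transition exists. It can be computed in the
Falicov-Kimball model, where one spin species does not move \cite{vDV}, but the
metal is then not a Fermi liquid. The closest mathematical work is
\cite{CKP}, where solutions are shown to exist at positive temperature when the
impurity problem is replaced by a second order approximation. Both phases
present an infrared difficulty, since nothing is known in advance about the
bath near the Fermi level. If the bath has a gap, an arbitrarily small $U$
creates a local moment. If it has none, a Kondo resonance is expected however
large $U$ is, and an expansion in $1/U$ cannot tell whether a very narrow
resonance sustains itself.

Our approach to the Fermi liquid comes from the work of Benfatto, Falco and Mastropietro
\cite{BFM} on the one dimensional model, which builds on \cite{BM}. They
control marginal quantities by {\it symmetry}. The symmetry is exact only in an
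effective model, the cut-offs add correction terms and anomalies to its Ward
Identities, and these identities, together with the Schwinger-Dyson equations,
give closed relations. In particular a Ward Identity evaluated at the lowest
available momentum, with twice that momentum as transfer, bounds the
renormalizations uniformly in the infrared cut-off \cite[App.~C]{BFM}.

We use this idea in \S\ref{s:WI}. In the metal the symmetry is gauge invariance in
imaginary time, the infrared cut-off is the temperature, and the anomaly is the
jump of the hybridization at zero frequency. The argument for the insulator has a similar form: there the symmetry is
a fermionic parity, which becomes exact when the low energy part of the bath is
detached. In both cases the correction terms are bounded by the very quantity
that we want to estimate, so that self-consistency closes the inequality.
Positivity takes the place of the Renormalization Group expansions of
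\cite{BFM}, and for this reason our results hold for {\it all} solutions.

\subsection{The self-consistency equation and the observables}

We set the rescaled hopping equal to $1$, so that the free density of states is
the semicircle law on $[-2,2]$. Let $\cP$ be the set of even probability
measures on $\R$. Given $\rho\in\cP$, let $\varepsilon:(0,1)\to\R$ be its
quantile function. The {\it Anderson model} with bath $\rho$ and repulsion
$U\ge0$ is
\begin{equation}\label{H}
H=\sum_{s=\up,\dn}\int_0^1\varepsilon(u)\,c^*_{u,s}c_{u,s}\,du
+V+Ux_\up x_\dn,\qquad
V=\sum_{s=\up,\dn}(d_s^*c_s+c_s^*d_s),
\end{equation}
where $d_s$, $c_{u,s}$ are fermionic fields, $c_s=\int_0^1c_{u,s}du$ and
$x_s=d_s^*d_s-\frac12$. The last two terms are bounded. Hence \eqref{H} defines
a dynamics $\alpha_t$ on the algebra of the anticommutation relations, with a
unique equilibrium (KMS) state $\la\cdot\ra$ at each inverse temperature
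$\beta<\infty$ \cite[\S5.2.4, \S5.4.1]{BR}. The {\it spectral function} is the
probability measure $A$ such that
\begin{equation}\label{A}
\la\{\alpha_t(d_\up),d_\up^*\}\ra=\int e^{-it\ep}A(d\ep).
\end{equation}
By particle-hole symmetry $A\in\cP$ and $\la x_s\ra=0$. The paramagnetic DMFT
equation at half filling is \cite{GKKR}
\begin{equation}\label{DMFT}
A=\rho,\qquad\rho\in\cP .
\end{equation}
We take \eqref{DMFT} as the definition of the model. A {\it zero temperature
solution} ($\beta=\infty$) is a weak limit $\rho$ of solutions at
$\beta_n\to\infty$, together with a weak-$*$ limit point of their states.

For a finite, positive, even measure $\mu$ put
$\tilde\mu(\om)=\int\frac{\om}{\om^2+\ep^2}\mu(d\ep)$, and define
\begin{equation}\label{defs}
r=\tilde\rho,\qquad g=\tilde A,\qquad D(\om)=\om+r(\om),\qquad
\Sigma=\frac1g-D .
\end{equation}
In the usual conventions $-ig(\om)$ and $-i\Sigma(\om)$ are the local Green
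function and the {\it self-energy} at the imaginary frequency $i\om$. For a
solution $r=g$, that is
\begin{equation}\label{sc}
g(\om)\,[\om+g(\om)+\Sigma(\om)]=1 .
\end{equation}
We write $\om_0=\pi/\beta$, $\cM=\om_0(2\mathbb Z+1)$ and
$\cM_+=\cM\cap(0,\infty)$. If $\beta=\infty$, then $\cM_+=(0,\infty)$.

\begin{proposition}\label{p:ex}
For every $U\ge0$ and $0<\beta\le\infty$ there is a solution. For every
solution, $\Sigma=\tilde\mu$ for a positive even measure $\mu$ of mass at most
$U^2/4$. The state of a zero temperature solution $\rho$ is a ground state for
the bath $\rho$, and its spectral function is $\rho$.
\end{proposition}

Let $m=x_\up-x_\dn$ and let $m(\tau)$ be its imaginary time evolution. The
{\it local susceptibility} at $\beta<\infty$, and the {\it local moment} and
{\it quasi-particle weight} at $\beta=\infty$, are defined by
\begin{equation}
\chi=\int_0^\beta\la m(\tau)m\ra\,d\tau,\qquad
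M^2=\lim_{\tau\to\infty}\la m(\tau)m\ra,\qquad
\frac1Z=1+\lim_{\om\downarrow0}\frac{\Sigma(\om)}\om .
\end{equation}
The density of states at the Fermi level is $g(0^+)/\pi$, which is $1/\pi$ at
$U=0$. We say that $\rho$ {\it has a gap} if $\rho([-a,a])=0$ for some $a>0$.

\subsection{The metallic phase}

\begin{theorem}\label{t:metal}
For every $U\ge0$ and $\beta\le\infty$, every solution satisfies
\begin{equation}\label{low}
1-\frac{U^2}2\le g(\om)\,[\om+g(\om)]\le1,\qquad\om\in\cM_+ .
\end{equation}
If $U<2$, no zero temperature solution has a gap. If $U\le1/2$, every solution
has $\chi\le6$ when $\beta<\infty$, and $M=0$ when $\beta=\infty$.
\end{theorem}

Thus for $U<\sqrt2$ the density of states at the Fermi level is bounded from
below. The value $2$ is the critical coupling of the Falicov-Kimball model.
A bound like \eqref{low} holds there too, so it does not imply the existence
of quasi-particles. That is the content of the next theorem.

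\subsection{Fermi liquid behavior}

\begin{theorem}\label{t:FL}
There are constants $U_0>0$ and $C$ such that, for $0\le U\le U_0$ and
$\beta\le\infty$, every solution satisfies
\begin{equation}\label{FL}
0\le\Sigma(\om)\le CU^2\om,\qquad\om\in\cM_+ .
\end{equation}
In particular every zero temperature solution has
\begin{equation}\label{pin}
g(0^+)=1,\qquad 1-CU^2\le Z\le1 .
\end{equation}
\end{theorem}

The first relation in \eqref{pin} says that the interaction does not
renormalize the density of states at the Fermi level. It was predicted from
perturbation theory in \cite{MH}. The second gives a sharp Fermi surface.
Indeed the occupation of a band level $\ep$ is
$\frac12-\frac1\pi\int_0^\infty\ep\,[\ep^2+(\om+\Sigma(\om))^2]^{-1}d\om$, and
the substitution $\om=|\ep|y$ shows that it jumps by $Z$ at $\ep=0$.

\subsection{The Mott insulator}

\begin{theorem}\label{t:ins}
Let $U>120$ and $\rho\in\cP$. Suppose that a ground state for the bath $\rho$
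has spectral function $\rho$. Then
\begin{equation}\label{gap}
\rho\big(\{|\ep|\le U/2-60\}\big)=0,\qquad M\ge0.9 .
\end{equation}
In particular this holds for every zero temperature solution.
\end{theorem}

The spectral weight between the Hubbard bands is exactly zero: no resonance
survives, however narrow. The moment is present although a zero temperature
solution has $\la m\ra=0$.

The three theorems establish the {\it Mott transition}. Let $U_{c1}$ be the
infimum of the couplings at which some zero temperature solution has a gap, and
$U_{c2}$ the supremum of those at which some zero temperature solution has
none. Then
\begin{equation}
2\le U_{c1}\le U_{c2}\le120 .
\end{equation}
We have not optimized the constants. We do not prove uniqueness of the
solution, nor the expected coexistence $U_{c1}<U_{c2}$, and we do not consider
magnetically ordered solutions.

\subsection{Contents of the paper}

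\begin{enumerate}
\item In \S\ref{s:imp} the Green function is written as the average of a free
propagator in a random time dependent potential. The sign of this propagator
turns the Schwinger-Dyson equation into a closed inequality, which leads to
Theorem \ref{t:metal}.

\item In \S\ref{s:WI} we derive the Ward Identity of the gauge symmetry. One of
its components bounds the vertex at the lowest frequency, and another bounds
the self-energy in terms of that vertex. This proves Theorem \ref{t:FL}.

\item In \S\ref{s:gap} we introduce an effective model with a conserved parity.
Its Ward Identity compares the low energy weight of $A$ with that of $\rho$,
and an iteration proves Theorem \ref{t:ins}. This section does not depend on
\S\ref{s:imp} and \S\ref{s:WI}.

\item Appendix \ref{a:ex} contains the proof of Proposition \ref{p:ex} and the
reduction to finite baths. Appendix \ref{a:FKG} contains a correlation
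inequality.
\end{enumerate}

The letter $C$ denotes absolute constants. We shall often use that
$\tilde\mu(\om)/\om$ is decreasing on $(0,\infty)$ and bounds
$|\tilde\mu'(\om)|$, so that
\begin{equation}\label{reg}
|\tilde\mu(\om')-\tilde\mu(\om)|\le(\om'-\om)\frac{\tilde\mu(\om)}\om,
\qquad0<\om<\om'.
\end{equation}

\section{Analysis of the Impurity Model}\label{s:imp}

\subsection{Functional integral representation}\label{ss:rep}

Let $\beta<\infty$ and let $\rho\in\cP$ be a {\it finite bath}, that is a
measure with finite support. We do not assume \eqref{DMFT}. Consider one spin
species at $U=0$, and put its one-particle Hamiltonian in tridiagonal form,
starting from the impurity orbital. After discarding the modes which decouple,
we get a finite chain with at least two sites, with strictly negative hopping
amplitudes and with the impurity at its first site. Let $H_0$ be the second
quantized Hamiltonian of the chain. In the occupation number basis, ordered
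along the chain, the matrices of $d$, $d^*$ and $e^{-\tau H_0}$ have
nonnegative entries. This is the known reason for the absence of a sign problem
in the Anderson model \cite{Yoo}.

The expansion of $\Tr e^{-\beta H_0}$ over occupation histories therefore
defines a probability measure $\PP_0$ for the path
$x:[0,\beta)\to\{\pm\frac12\}$ of $d^*d-\frac12$. The path has finitely many
jumps. A {\it potential} is a real measurable function $v$ on $[0,\beta)$ with
$|v|\le U/2$. Let $\PP_v$ be the probability measure proportional to
$e^{-\int vx}\PP_0$. Let $G_v(\tau,\tau')$ be the time ordered expectation of
$d(\tau)d^*(\tau')$ for the time dependent Hamiltonian $H_0+v(\tau)d^*d$. It is
real, bounded, continuous for $\tau\ne\tau'$, and
\begin{equation}\label{sign}
(\tau-\tau')\,G_v(\tau,\tau')\ge0,\qquad\tau,\tau'\in[0,\beta).
\end{equation}
We also regard $G_v$ as an integral operator on $L^2(0,\beta)$. Since the
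Hamiltonian is quadratic,
\begin{gather}
G_v=G_0-G_0vG_v=G_0-G_vvG_0,\label{dyson}\\
\Cov_v(x(\tau),x(\tau'))=-G_v(\tau,\tau')\,G_v(\tau',\tau),
\qquad\tau\neq\tau',\label{wick}\\
G_0e_\nu=\frac i{D(\nu)}\,e_\nu,\qquad
e_\nu(\tau)=\beta^{-1/2}e^{-i\nu\tau},\quad\nu\in\cM .\label{G0}
\end{gather}

In the interacting model the paths $(x_\up,x_\dn)$ have the law
$\PP\propto e^{-U\int x_\up x_\dn}\,\PP_0\otimes\PP_0$, with expectation $\E$.
Given $x_\dn$, the up electrons are free fermions in the potential $v=Ux_\dn$.
Hence, if $O=x_\dn d_\up$ and $0\le\tau'<\tau<\beta$,
\begin{equation}\label{rep}
\begin{split}
G(\tau-\tau')&:=\la d_\up(\tau)d_\up^*(\tau')\ra=\E\,G_v(\tau,\tau'),\\
\Xi(\tau-\tau')&:=\la O(\tau)O^*(\tau')\ra
=\E\,[x_\dn(\tau)\,G_v(\tau,\tau')\,x_\dn(\tau')].
\end{split}
\end{equation}
Put $X_s=\int_0^\beta x_s(\tau)d\tau$. The following inequality, of the type
introduced by Newman \cite{New}, is proved in Appendix \ref{a:FKG}.

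\begin{lemma}\label{l:var}
Let $F$ be a real function of the potential such that
$|F(v)-F(v')|\le L\|v-v'\|_1$. Then
$\Var F(Ux_\dn)\le U^2L^2\Var X_\dn$.
\end{lemma}

\subsection{The Schwinger-Dyson equation and a closed inequality}

Define
\[
K_\ep(\tau)=\frac{\cosh[\ep(\beta/2-\tau)]}{2\cosh(\beta\ep/2)},\qquad
K_\mu(\tau)=\int K_\ep(\tau)\,\mu(d\ep),\qquad0\le\tau\le\beta .
\]
We have $0<K_\ep\le K_\ep(0)=\frac12$ and $K_\ep''=\ep^2K_\ep$. Two
integrations by parts give, for $\om\in\cM_+$,
\begin{gather}
\int_0^\beta e^{i\om\tau}K_\mu(\tau)\,d\tau=i\tilde\mu(\om),\label{four}\\
\int_0^{\pi/\om}\sin(\om\tau)K_\mu(\tau)\,d\tau
=\int\frac{\om}{\om^2+\ep^2}\Big[\frac12+K_\ep\Big(\frac\pi\om\Big)\Big]\mu(d\ep)
\in\Big[\frac{\tilde\mu(\om)}2,\tilde\mu(\om)\Big].\label{hump}
\end{gather}
By the KMS condition $G=K_A$ and $\Xi=K_B$. Here $B$ is defined as in \eqref{A}
with $O$ in place of $d_\up$, and it is even by particle-hole symmetry.

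\begin{lemma}\label{l:SD}
For every $\rho\in\cP$, $\beta<\infty$ and $\om\in\cM_+$,
\begin{equation}\label{closed}
1-D(\om)g(\om)\le\frac{U^2}{2D(\om)}
\int\frac{\om}{\om^2+\ep^2}\Big[\frac12+K_\ep\Big(\frac\pi\om\Big)\Big]A(d\ep)
\le\frac{U^2g(\om)}{2D(\om)} .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:cont} it is enough to consider a finite bath. Equation
\eqref{dyson} gives $G_v=G_0-G_0vG_0+G_0vG_vvG_0$. We take the expectation and
use $\E v=0$, \eqref{G0} and \eqref{four}. The result is the Schwinger-Dyson
equation
\[
g=\frac1D-\frac{U^2\tilde B}{D^2}.
\]
By \eqref{sign} and \eqref{rep}, $\Xi(\tau)\le G(\tau)/4$ on $(0,\beta)$.
Therefore \eqref{hump} gives
\[
\tilde B(\om)\le2\int_0^{\pi/\om}\sin(\om\tau)\,\Xi(\tau)\,d\tau
\le\frac12\int_0^{\pi/\om}\sin(\om\tau)\,G(\tau)\,d\tau ,
\]
and a second use of \eqref{hump} proves \eqref{closed}.
\end{proof}

\subsection{The susceptibility}

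We say that a bath is {\it metallic} (at the given $\beta<\infty$) if
\begin{equation}\label{met}
D(\om)^2\ge\om^2+(0.9)^2,\qquad r(\om)\le2,\qquad\om\in\cM_+ .
\end{equation}

\begin{lemma}\label{l:chi}
For a finite metallic bath and $U\le1/2$, every potential satisfies
\begin{equation}\label{L2}
\|G_v(\cdot,\tau)\|_2^2\le1.07,\qquad\|G_v(\tau,\cdot)\|_2^2\le1.07,\qquad
\|G_v-G_0\|\le U .
\end{equation}
Moreover $\Var X_s\le3\beta/2$ and $\chi\le6$.
\end{lemma}

\begin{proof}
By \eqref{G0} and \eqref{met}, $\|G_0\|\le10/9$, so that
$\|G_0v\|\le5U/9\le5/18$. Also
\[
\|G_0(\cdot,\tau)\|_2^2=\frac1\beta\sum_{\nu\in\cM}\frac1{D(\nu)^2}
\le\frac1\beta\sum_{\nu\in\cM}\frac1{\nu^2+(0.9)^2}\le\frac59 .
\]
Now \eqref{L2} follows from \eqref{dyson}, since
$\frac59(\frac{18}{13})^2<1.07$.

By \eqref{wick} and the Schwarz inequality,
$|\Cov_v(\int x,x(\tau))|\le1.07$ for every $\tau$. Hence
$\Var_v(\int x)\le1.07\beta$, and $F(v)=\E_v\int x$ satisfies the hypothesis of
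Lemma \ref{l:var} with $L=1.07$. By conditioning on $x_\dn$ we get
\[
\Var X_\up\le1.07\,\beta+\tfrac14(1.07)^2\Var X_\dn .
\]
The two variances are equal, so they are at most $3\beta/2$. Finally
$\chi=\beta^{-1}\Var(X_\up-X_\dn)\le6$.
\end{proof}

\subsection{Proof of Theorem \ref{t:metal}}\label{ss:pf1}

For a solution $D=\om+g\ge g$. Thus, for $\beta<\infty$, the lower bound in
\eqref{low} follows from \eqref{closed}. It passes to the limit
$\beta\to\infty$, by taking frequencies in $\cM_+$ which converge to a given
$\om>0$. The upper bound follows from \eqref{sc} and $\Sigma\ge0$.

As $\beta\to\infty$, $K_\ep(\tau)\to\frac12e^{-\tau|\ep|}$ uniformly in $\ep$
and locally uniformly in $\tau$. If a zero temperature solution has
$\rho([-a,a])=0$, the first inequality in \eqref{closed} therefore gives
\[
1-g(\om)[\om+g(\om)]\le\frac{U^2}4\big(1+e^{-\pi a/\om}\big).
\]
Since $g(\om)\le\om/a^2$, the limit $\om\to0$ shows that $U\ge2$.

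Let now $U\le1/2$ and $\beta<\infty$. By \eqref{low}, a solution has $r=g\le1$
and $D^2=\om D+gD\ge\om^2+7/8$. As $7/8>(0.9)^2$, Lemma \ref{l:cont} shows that
{\it it is a weak limit of finite metallic baths}. Lemmas \ref{l:chi} and
\ref{l:cont} give $\chi\le6$, and then $M=0$ at zero temperature. \qed

\section{Ward Identities and the Quasi-Particle Weight}\label{s:WI}

In \S\ref{ss:an}--\ref{ss:se} the bath is finite and metallic, $U\le1/2$ and
$\om_0\le1$. We measure the regularity of the bath by
\begin{equation}\label{Lam}
\Lambda=1+\sup_{\nu\in\cM_+}\frac{|r(\nu+2\om_0)-r(\nu)|}{2\om_0}.
\end{equation}
A priori $\Lambda$ may be of order $\beta$. It is essential that the final
bound be at most linear in $\Lambda$.

\subsection{The Ward Identity and its anomaly}\label{ss:an}

Let $\Theta$ be the operator of multiplication by $e^{-2i\om_0\tau}$, so that
$\Theta e_\nu=e_{\nu+2\om_0}$. This gauge transformation commutes with $v$.
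Since $G_v=(G_0^{-1}+v)^{-1}$, we have
$[\Theta,G_v]=G_v[G_0^{-1},\Theta]G_v$, that is
\begin{equation}\label{WI}
\Theta G_v-G_v\Theta=-i\sum_{\nu\in\cM}\delta(\nu)\,
G_v|e_{\nu+2\om_0}\ra\la e_\nu|G_v,\qquad
\delta(\nu)=D(\nu+2\om_0)-D(\nu).
\end{equation}
The term $\nu=-\om_0$ is the {\it anomaly}. It does not vanish with $\om_0$,
since $D$ is odd and
\begin{equation}\label{anom}
\delta(-\om_0)=2D(\om_0)\in[1.8,\,6].
\end{equation}
The other terms are the {\it corrections}. For $\nu\ne-\om_0$ the frequencies
$\nu$ and $\nu+2\om_0$ have the same sign, and both have modulus at least
$|\nu|/3$. By \eqref{Lam}, \eqref{reg} and \eqref{met},
\begin{equation}\label{corr}
|\delta(\nu)|\le2\om_0\Lambda,\qquad
|\delta(\nu)|\le2\om_0\,[1+h(\nu)],\qquad
h(\nu)=\min\{\Lambda,\,6/|\nu|\}.
\end{equation}

\subsection{The vertex function}

\begin{lemma}\label{l:Lp}
There is an absolute constant $U_1\in(0,1/2]$ such that, for $U\le U_1$, every
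potential satisfies
$\|G_v(\cdot,\tau)\|_{4/3}+\|G_v(\tau,\cdot)\|_{4/3}\le C$.
\end{lemma}

\begin{proof}
Let $A_0$ be the spectral function at $U=0$. Then $G_0(\tau,0)=K_{A_0}(\tau)$
and $1/D=\tilde A_0$. The function $K_{A_0}$ is at most $\frac12$, symmetric
about $\beta/2$, and decreasing on $[0,\beta/2]$. Given $0<\tau\le\beta/2$,
choose $\om\in\cM_+$ with $\tau/2\le\pi/\om\le\tau$. By \eqref{hump},
$2K_{A_0}(\tau)/\om\le1/D(\om)\le10/9$. Thus $K_{A_0}(\tau)\le C/(1+\tau)$, and
the claim holds for $v=0$.

The Marcinkiewicz theorem \cite[Ch.~XV]{Zyg} says that a Fourier multiplier on
the circle has norm at most $C_pK$ on $L^p$, $1<p<\infty$, if its symbol and
the variation of its symbol on each dyadic block are bounded by $K$. This norm
does not depend on the length of the circle. By \eqref{reg} for $\tilde A_0$,
the symbol $n\mapsto1/D((2n+1)\om_0)$ satisfies the hypothesis with an absolute
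$K$. Hence $G_0$, and its transpose $-G_0$, have norm at most $C$ on $L^{4/3}$.
For small $U$ the claim follows from \eqref{dyson}.
\end{proof}

Consider the propagator at the lowest frequency,
$R(v)=\la e_{\om_0},G_ve_{\om_0}\ra$. Its derivative with respect to $v$ is the
density vertex. This is a marginal quantity: the single terms of its expansion
in $v$ contain powers of $\log\beta$. The Ward Identity shows that they cancel
when $\Lambda$ is bounded.

\begin{lemma}\label{l:vertex}
If $U\le U_1$, then $|R(v)-R(v')|\le C\om_0\sqrt\Lambda\,\|v-v'\|_1$ for all
potentials $v,v'$.
\end{lemma}

\begin{proof}
Fix $v$ and $\tau\in(0,\beta)$, and put
\[
p_\nu=\int_0^\beta G_v(\tau,\tau')e^{-i\nu\tau'}d\tau',\qquad
q_\nu=\int_0^\beta e^{i\nu\tau'}G_v(\tau',\tau)\,d\tau'.
\]
By the resolvent identity,
$\delta R/\delta v(\tau)=-\beta^{-1}p_{\om_0}q_{\om_0}$. As $G_v$ is real,
$|q_{\om_0}|=|q_{-\om_0}|$.

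The left side of \eqref{WI} has the continuous kernel
$(e^{-2i\om_0\tau}-e^{-2i\om_0\tau'})G_v(\tau,\tau')$, which vanishes on the
diagonal. The kernel of the right side is continuous too, because $\delta$ is
bounded and the rows and columns of $G_v$ are continuous with values in $L^2$.
On the diagonal we get $\sum_\nu\delta(\nu)p_{\nu+2\om_0}q_\nu=0$. We isolate
the anomaly and use \eqref{anom} and \eqref{corr}:
\begin{equation}\label{vert}
\frac{|p_{\om_0}q_{-\om_0}|}\beta\le C\om_0\,
\frac1\beta\sum_{\nu\in\cM}[1+h(\nu)]\,|p_{\nu+2\om_0}|\,|q_\nu|
\le C\om_0\big(\|p\|_2\|q\|_2+\|h\|_2\|p\|_4\|q\|_4\big).
\end{equation}
Here the norms refer to the measure $\beta^{-1}\sum_{\nu\in\cM}$. The norms
$\|p\|_2,\|q\|_2$ are bounded by \eqref{L2}. The norms $\|p\|_4,\|q\|_4$ are
bounded by Lemma \ref{l:Lp} and the Hausdorff-Young inequality. Finally
$\|h\|_2^2\le\frac2\pi\int_0^\infty h(\nu)^2d\nu\le C\Lambda$. So
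$|\delta R/\delta v(\tau)|\le C\om_0\sqrt\Lambda$, and we integrate along the
segment from $v$ to $v'$.
\end{proof}

\subsection{The self-energy}\label{ss:se}

\begin{lemma}\label{l:se}
If $U\le U_1$, then $g(\om_0)^2\,\Sigma(\om_0)\le CU^2\Lambda\,\om_0$.
\end{lemma}

\begin{proof}
We take the matrix element of \eqref{WI} between $e_{\om_0}$ and $e_{-\om_0}$.
Since $\la e_{-\om_0},G_ve_{-\om_0}\ra=\bar R$, we obtain
\[
2\,\mathrm{Im}\,R=2D(\om_0)|R|^2+\sum_{\nu\ne-\om_0}\delta(\nu)\,
\la e_{\om_0},G_ve_{\nu+2\om_0}\ra\,\la e_\nu,G_ve_{-\om_0}\ra .
\]
The matrix elements in the sum are off-diagonal, so we may replace $G_v$ by
$G_v-G_0$ in them. By \eqref{corr}, \eqref{L2} and the Schwarz inequality, the
modulus of the sum is at most $2\om_0\Lambda U^2$.

Now put $v=Ux_\dn$ and take the expectation. By \eqref{rep} and \eqref{four},
$\E R=ig(\om_0)$. Since $g-Dg^2=g^2\Sigma$, we find
\begin{equation}\label{opt}
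g(\om_0)^2\,\Sigma(\om_0)\le D(\om_0)\,\E|R-\E R|^2+\om_0\Lambda U^2 .
\end{equation}
We apply Lemma \ref{l:var} to the real and imaginary parts of $R$. By Lemmas
\ref{l:vertex} and \ref{l:chi},
\[
\E|R-\E R|^2\le CU^2\om_0^2\Lambda\beta=\pi CU^2\Lambda\,\om_0 .
\]
As $D(\om_0)\le3$, the claim follows from \eqref{opt}.
\end{proof}

\subsection{Proof of Theorem \ref{t:FL}}

Let $\rho$ be a solution with $U\le U_1$ and $\beta<\infty$, and put
$\zeta=\Sigma(\om_0)/\om_0$, a finite number. By Proposition \ref{p:ex},
$0\le\Sigma(\om)\le\zeta\om$ on $\cM_+$ and $\zeta\le U^2/(4\om_0^2)$. So we
must prove that $\zeta\le CU^2$, and we may assume $\om_0\le1$.

As shown in \S\ref{ss:pf1}, $\rho$ is a limit of finite metallic baths. By
Lemma \ref{l:cont} it therefore satisfies the bound of Lemma \ref{l:se}. By
\eqref{low}, $g(\om_0)\ge7/16$. Hence
\begin{equation}\label{c1}
\zeta\le CU^2\Lambda .
\end{equation}
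On the other hand \eqref{sc} says that $r(\om)=g(\om)=\phi(\om+\Sigma(\om))$,
with $\phi(y)=\frac12(\sqrt{y^2+4}-y)$, and $|\phi'|\le\frac12$ on
$[0,\infty)$. By \eqref{reg}, $\Sigma$ has Lipschitz constant at most $\zeta$
on $[\om_0,\infty)$. Hence
\begin{equation}\label{c2}
\Lambda\le1+\tfrac12(1+\zeta).
\end{equation}
The bounds \eqref{c1} and \eqref{c2} give $\zeta\le CU^2(2+\zeta)$. If $U_0$ is
so small that $CU_0^2\le\frac12$, then $\zeta\le4CU^2$, which proves
\eqref{FL}. The bound is uniform in $\beta$, so it holds for zero temperature
solutions, and then \eqref{pin} follows from \eqref{sc}. \qed

\section{The Effective Model and the Mott Gap}\label{s:gap}

\subsection{Removal of the low energy modes}

Let $\rho\in\cP$ be any bath and $\la\cdot\ra$ any ground state for it. Let
$\cH$ be the GNS Hilbert space and $\Psi$ the cyclic vector. In this section
$H\ge0$ denotes the generator of the dynamics on $\cH$, with $H\Psi=0$. An
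element in the domain of the generator of $\alpha_t$ preserves $\Dom H$, and
its commutator with $H$ is computed from \eqref{H}.

Fix $0\le b<a$ with $b<U/2$. Let $P$ be the spectral projection of $H$ on
$[0,b]$, and put
\[
w(a)=\rho([-a,a]),\qquad
I_k=\int_{|\ep|>a}\frac{\rho(d\ep)}{(|\ep|-b)^k}.
\]
By \eqref{A},
\begin{equation}\label{Ab}
A([-b,b])=\|Pd_\up\Psi\|^2+\|Pd_\up^*\Psi\|^2 .
\end{equation}
We shall use the following elementary fact. If $\lambda>b$ and $Y:P\cH\to\cH$
is bounded, then the equation $(H+\lambda)X-XH=Y$ has a unique bounded solution
$X:P\cH\to\cH$ with range in $\Dom H$, and
\begin{equation}\label{syl}
X=\int_0^\infty e^{-\theta(H+\lambda)}\,Y\,e^{\theta H}\,d\theta,\qquad
\|X\|\le\frac{\|Y\|}{\lambda-b}.
\end{equation}

Let $J$ be the set of {\it high modes} $z=(u,s)$, those with
$\lambda_z:=|\varepsilon(u)|>a$. The symbol $\int_Jdz$ includes the sum over
$s$. For $z\in J$ we put
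\[
(\psi_z,Y_z)=(c_{u,s},-d_s)\ \text{ if }\varepsilon(u)>0,\qquad
(\psi_z,Y_z)=(c^*_{u,s},d^*_s)\ \text{ if }\varepsilon(u)<0,
\]
and $\psi(f)=\int_J\bar f(z)\psi_z\,dz$. Thus $\psi(f)$ annihilates particles
and holes. If $f$ and $\lambda f$ are in $L^2(J)$, the equation of motion is
\[
[H,\psi(f)]=-\psi(\lambda f)+\int_J\bar f(z)Y_z\,dz .
\]
We differentiate $e^{-\theta H}\psi(e^{-\theta\lambda}f)e^{\theta H}P$, which
tends to $0$ as $\theta\to\infty$, and integrate over $\theta$. This gives a
{\it pull-through formula}, as in \cite{Fro}:
\begin{equation}\label{pull}
\psi(f)P=\int_J\bar f(z)B_z\,dz,\qquad(H+\lambda_z)B_z-B_zH=Y_zP,\qquad
\|B_z\|\le\frac1{\lambda_z-b},
\end{equation}
where $B_z$ is given by \eqref{syl}. The formula extends to all $f\in L^2(J)$.
For an orthonormal basis $(f_j)$ of $L^2(J)$, Parseval's identity gives
\begin{equation}\label{num}
\sum_j\|\psi(f_j)\Psi\|^2=\int_J\|B_z\Psi\|^2dz\le2I_2<\infty .
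\end{equation}

By the anticommutation relations, the sum in \eqref{num} is still finite if
$\Psi$ is multiplied by a polynomial in the smeared fields. So the number
operator $N_>=\sum_j\psi(f_j)^*\psi(f_j)$ is densely defined. A representation
with a densely defined number operator is a multiple of the Fock representation
\cite[Theorem 5.2.14]{BR}. Hence $\cH=\mathcal F\otimes\mathcal K$, where the
impurity and the high modes act irreducibly on their Fock space $\mathcal F$
and trivially on $\mathcal K$.

The {\it effective model} is the Hamiltonian $H_>$ on $\mathcal F$ obtained
from \eqref{H} by keeping only the impurity and the high modes. The coupling to
the other modes is
\[
W=\sum_s(d_s^*c_s^<+c_s^{<*}d_s),\qquad
c_s^<=\int_{|\varepsilon(u)|\le a}c_{u,s}\,du,\qquad\|W\|\le2\sqrt{w(a)} .
\]
The groups $e^{it(H-W)}$ and $e^{itH_>}\otimes1$ generate the same evolution of
the impurity and of the high modes. By irreducibility they differ by a unitary
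acting on $\mathcal K$. Therefore {\it a bounded operator on $\mathcal F$ which
commutes with $H_>$ commutes with $H-W$}.

\subsection{The Ward Identity for the parity}

Let $N_0$ be the projection on the empty and doubly occupied states of the
impurity, so that $Ux_\up x_\dn=\frac U2N_0-\frac U4$. The operator
$N=N_0+N_>$ counts the excitations of the effective model. Let $Q$ be the
projection on the subspace where $N$ is odd. Then
\begin{equation}\label{odd}
\xi\,Q=(1-Q)\,\xi\qquad\text{for }\xi=d_s,\ d_s^*,\ \psi(f),\ \psi(f)^* .
\end{equation}
Thus $Q$ commutes with $H_>$. In the full model $Q$ preserves $\Dom H$, and its
conservation law acquires a correction:
\begin{equation}\label{WIQ}
[H,Q]=[W,Q],\qquad\|[W,Q]\|\le\|W\|\le2\sqrt{w(a)} .
\end{equation}

\begin{proposition}\label{p:contr}
Define $\kappa_1,\kappa_2>0$ by
\[
\kappa_1^2=\frac4{(U/2-b)^2}+2I_2,\qquad\kappa_2^2=\frac4{(U/2-b)^2}+8I_4 .
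\]
If $\kappa_1<1$, then
\begin{equation}\label{contr}
A([-b,b])\le\frac{4\kappa_2^2}{(1-\kappa_1)^2}\;\rho([-a,a]) .
\end{equation}
\end{proposition}

There is no additive error in \eqref{contr}. A linear relation between the two
low energy weights was derived in \cite{MSKRF}, under the assumption that the
low and high energy scales are widely separated.

\begin{proof}
Put $\eta=\|QP\|$ and $w=w(a)$. We bound the two kinds of excitations in the
odd sector in terms of $\eta$ itself.

{\it High modes.} By \eqref{pull}, \eqref{odd} and \eqref{WIQ}, the operator
$X=(1-Q)B_z$ satisfies
\[
(H+\lambda_z)X-XH=Y_zQP-[W,Q]B_z .
\]
Hence \eqref{syl} gives
\begin{equation}\label{e1}
\|(1-Q)B_z\|\le\frac\eta{\lambda_z-b}+\frac{2\sqrt w}{(\lambda_z-b)^2}.
\end{equation}

{\it Impurity.} Let $T=(d_\up+d_\up^*)N_0$. Then $T^*T=N_0$, $N_0T=0$ and
\begin{equation}\label{HT}
[H,T]=-\frac U2\,T+[V,T],\qquad\|[V,T]\|\le\|V\|\le2 .
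\end{equation}
The norm bound holds because $V$ exchanges the ranges of $N_0$ and $1-N_0$, so
that $VT$ acts within the first and $TV$ within the second. By \eqref{HT} and
\eqref{WIQ}, the operator $X=TQP$ satisfies
\[
(H+U/2)X-XH=[V,T]\,QP+T\,[W,Q]\,P .
\]
Hence \eqref{syl} gives
\begin{equation}\label{e2}
\|TQP\|\le\frac{2\eta+2\sqrt w}{U/2-b}.
\end{equation}

{\it Closed inequality.} On the range of $Q$ we have $N\ge1$. If $\varphi$ is a
unit vector in $P\cH$, then by \eqref{odd} and \eqref{pull}
\[
\|Q\varphi\|^2\le\|N_0Q\varphi\|^2+\sum_j\|\psi(f_j)Q\varphi\|^2
=\|TQ\varphi\|^2+\int_J\|(1-Q)B_z\varphi\|^2dz .
\]
We insert \eqref{e1} and \eqref{e2} and use the Minkowski inequality. The
result is $\eta\le\kappa_1\eta+\kappa_2\sqrt w$, that is
$\eta\le\kappa_2\sqrt w/(1-\kappa_1)$.

Finally, for $\xi=d_\up,d_\up^*$ we have
$P\xi\Psi=PQ\,\xi(1-Q)\Psi+P\xi\,Q\Psi$, and the map
$\varphi\mapsto(d_\up\varphi,d_\up^*\varphi)$ is an isometry. So \eqref{Ab}
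gives $A([-b,b])^{1/2}\le\|PQ\|+\|Q\Psi\|\le2\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{t:ins}}

Assume now $A=\rho$ and $U>120$. Since \eqref{contr} shrinks the energy window,
we iterate it on windows which converge to a nontrivial one. Put
\[
a_*=U/2-60>0,\qquad a_n=a_*+40\cdot2^{-n},\quad n\ge0 .
\]
We prove by induction that
\begin{equation}\label{ind}
w(a_n)\le32^{-n}.
\end{equation}
This is trivial for $n=0$. Suppose that it holds up to $n$, and take $a=a_n$
and $b=a_{n+1}$, so that $U/2-b\ge40$. We split the set $\{|\ep|>a_n\}$ into
shells. Its part with $|\ep|>a_1$ has mass at most $1$, and there
$|\ep|-b\ge10$. For $1\le j\le n-1$, the shell $a_{j+1}<|\ep|\le a_j$ has mass
at most $32^{-j}$, and there $|\ep|-b\ge a_{j+1}-a_{j+2}=10\cdot2^{-j}$.
Therefore
\begin{equation}\label{Ik}
I_2\le10^{-2}\sum_{j\ge0}8^{-j}=\frac8{700},\qquad
I_4\le10^{-4}\sum_{j\ge0}2^{-j}=2\cdot10^{-4}.
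\end{equation}
It follows that $\kappa_1\le0.16$ and $\kappa_2^2\le0.0041$. The constant in
\eqref{contr} is then at most $0.0164/(0.84)^2<1/32$. This proves \eqref{ind},
and the limit $n\to\infty$ gives $w(a_*)=0$.

It remains to bound the moment. Take $a=a_*$ and $b=0$. Then $W=0$ and $P$ is
the projection on $\ker H$. The bound on $I_2$ in \eqref{Ik} still holds, by
the same decomposition into shells. By \eqref{HT} and \eqref{syl},
$\|N_0\Psi\|=\|T\Psi\|\le4/U$. Together with \eqref{num} this gives
\[
\la N\ra\le(4/U)^2+2I_2<0.03 .
\]
Let $S$ be the parity of the number of down fermions in $\mathcal F$, where we
count the impurity electron, the particles and the holes. It commutes with
$H_>$, and hence with $H$. So $S\Psi$ is a unit vector in $\ker H$. The
operators $S$, $m$ and $N$ commute, $\|Sm\|\le1$, and $Sm=1$ on the subspace
$N=0$. We conclude that
\[
M=\|Pm\Psi\|\ge\la S\Psi,m\Psi\ra\ge1-2\la N\ra\ge0.9 .
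\]
This proves \eqref{gap}. \qed

\appendix

\section{Existence of Solutions and Finite Baths}\label{a:ex}

If $\rho_n\to\rho$ weakly in $\cP$, the quantile functions converge almost
everywhere. So the free one-particle groups converge strongly and, by the Dyson
series, $\alpha^{(n)}_t(X)\to\alpha_t(X)$ in norm for every $X$. We use the
following result \cite[Proposition 5.3.25]{BR}. If the dynamics converge in
this sense and $\beta_n\to\beta\le\infty$, then every weak-$*$ limit point of
the $\beta_n$-KMS states is a $\beta$-KMS state for $\alpha_t$, or a ground
state if $\beta=\infty$. Along a subsequence on which the states converge, the
real time correlations converge. By L\'evy's theorem their spectral measures
converge weakly.

\begin{lemma}\label{l:cont}
Let $\beta<\infty$ be fixed and $\rho_n\to\rho$ weakly in $\cP$. Then
$A_n\to A$ weakly, $\chi_n\to\chi$, and $r_n(\om)$, $\om r_n(\om)$ converge
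uniformly on $[\om_0,\infty)$. Moreover, if a zero temperature solution is a
limit of solutions with bounded $\chi$, then it has $M=0$.
\end{lemma}

\begin{proof}
At $\beta<\infty$ the KMS state is unique. So the states converge, and
$A_n\to A$. Let $\gamma$ be the spectral measure of $\la\alpha_t(m)m\ra$. The
KMS condition gives
\[
\chi=\int\frac{2\tanh(\beta\ep/2)}\ep\,\gamma(d\ep).
\]
The integrand is bounded and continuous, so $\chi_n\to\chi$. It also increases
with $\beta$. Hence, if $\chi_n\le K$ along $\beta_n\to\infty$, the limit
measure satisfies $\beta'\gamma(\{0\})\le K$ for every $\beta'$, and
$M^2=\gamma(\{0\})=0$. Finally, the functions $\om r_n(\om)$ increase to $1$
and converge pointwise to $\om r(\om)$, which is continuous and also increases
to $1$. So they converge uniformly on $[\om_0,\infty)$.
\end{proof}

Finite baths are dense in $\cP$. By the lemma, at fixed $\beta$ the quantities
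$g(\om)$, $\Sigma(\om)$, $\Lambda$, $\sup_{\cM_+}r$ and
$\inf_{\cM_+}(D^2-\om^2)$ are continuous functions of the bath. This is what we
used in \S\ref{s:imp} and \S\ref{s:WI}.

\begin{proof}[Proof of Proposition \ref{p:ex}]
Put $(X,Y)=\la\{X^*,Y\}\ra$ and $\mathcal LX=[X,H]$. Then
$\mathcal Ld_\up=c_\up+UO$, with $O=x_\dn d_\up$ and $(O,O)=\frac14$. The
operator $O$ is orthogonal to $d_\up$ and to the bath fields. Hence
$\int\ep^2A(d\ep)=1+U^2/4$. The measures in $\cP$ with second moment at most
$1+U^2/4$ form a convex, weakly compact set, and $\rho\mapsto A$ maps it
continuously into itself. The Schauder-Tychonoff theorem gives a solution for
every $\beta<\infty$. Compactness gives a zero temperature solution, and the
result quoted above shows that its state is a ground state with $A=\rho$.

The representation of $\Sigma$ is classical. For a finite bath, $\mathcal L$ is
self-adjoint on the finite dimensional space of odd operators, and $A$ is the
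spectral measure of $d_\up$. On the span of $d_\up$ and of the annihilators of
the up bath modes, $\mathcal L$ is compressed to the one-particle Hamiltonian.
This span is coupled to its orthogonal complement only by $d_\up\mapsto UO$.
Let $\mu$ be the spectral measure of $UO$ for the compression of $\mathcal L$
to the complement; its mass is $U^2/4$. The Schur complement formula gives
\[
\Big[\int\frac{A(d\ep)}{\ep-i\om}\Big]^{-1}
=-i\om-\int\frac{\rho(d\ep)}{\ep-i\om}-\int\frac{\mu(d\ep)}{\ep-i\om}.
\]
We take imaginary parts and symmetrize $\mu$, and find $\Sigma=\tilde\mu$.
General baths and zero temperature solutions follow by taking vague limits of
the measures $\mu$.
\end{proof}

\section{A Correlation Inequality}\label{a:FKG}

We prove Lemma \ref{l:var}. The FKG inequality \cite{FKG} says that increasing
functions have nonnegative covariance under a probability $p$ on
$\{\pm\frac12\}^n$ which satisfies $p(y\vee y')p(y\wedge y')\ge p(y)p(y')$. If
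$p>0$, it is enough to check this lattice condition for $y,y'$ which differ in
two coordinates.

Let $\tau_j=j\beta/n$, $0\le j<n$, and let $p$ be the law of $(x(\tau_j))_j$
under $\PP_0$. It is strictly positive, because $e^{-\tau H_0}$ has strictly
positive entries in the one-particle sector. Tilting $p$ by
$\exp\sum_jh_jx(\tau_j)$ amounts to inserting the operators $e^{h_jd^*d}$ in
the trace. This preserves both the Wick rule and the positivity of the matrix
entries. Hence \eqref{sign} and \eqref{wick} hold for the tilted measure, and
they show that any two coordinates have nonnegative covariance. Letting
$h_j\to\pm\infty$ for all the other coordinates, we see that the same is true
conditionally on any values of those coordinates. This is the lattice condition
for $p$.

The law of $(-x(\tau_j))_j$ satisfies the lattice condition too. So does the
law of the pair $(x_\up(\tau_j),-x_\dn(\tau_j))_j$ under the measure
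proportional to
\[
\exp\Big[-\frac{U\beta}n\sum_jx_\up(\tau_j)\,x_\dn(\tau_j)\Big]\;
\PP_0\otimes\PP_0 ,
\]
since $U\ge0$. We apply the FKG inequality and let $n\to\infty$. The paths have
finitely many jumps, so their step interpolations converge in $L^1$. It follows
that any two bounded, $L^1$-continuous, increasing functions of $x_\dn$ have
nonnegative covariance under $\PP$.

By the hypothesis of the lemma, $ULX_\dn+F(Ux_\dn)$ and $ULX_\dn-F(Ux_\dn)$ are
two such functions. Their covariance is $U^2L^2\Var X_\dn-\Var F(Ux_\dn)$, and
the lemma follows. \qed

\end{document}
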